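\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\N{\mathrm{N}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\ff{\mathfrak{f}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\fq{\mathfrak{q}}
\def\fQ{\mathfrak{Q}}
\def\ft{\mathfrak{t}}
\def\cB{\mathcal{B}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Stark units modulo squares \\ over totally real fields}
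\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an abelian extension of a totally real field of arbitrary degree, and suppose that a real place splits completely in $K$. Without assuming Stark's conjecture, we construct a canonical unit of $K$ modulo squares. Under the equivariant Tamagawa number conjecture it is the class of the Stark unit.

We then compute this class. Its signs are given by the parities of the smoothed partial zeta values at $s=0$, that is, of values of the integral Shintani cocycle. The class itself has a closed expression in terms of a Brumer--Stark unit. There is a version of both formulas for Rubin--Stark elements of any rank.

Finally, the method yields Gross's ``tower of fields'' congruence over $\Z$ with no CM hypothesis on the top field. The main input is a theorem of Dasgupta, Kakde, and Silliman.
\end{abstract}

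\tableofcontents

\section*{Introduction}

This paper concerns the units whose existence is predicted by Stark's conjecture at a real place of a totally real field $F$. Charollois, Dasgupta, and Greenberg \cite{CDG} realized the smoothed partial zeta values of $F$ as values of an integral Shintani cocycle, with a view toward leading terms of $p$-adic $L$-functions and Gross--Stark units. At finite places this program has been very successful. The Gross--Stark conjecture \cite{DKV} and the Brumer--Stark conjecture (\cite{DK1}, \cite{DKSW}) are now theorems, and there is a $p$-adic analytic formula for Brumer--Stark units \cite{DK2}.

Much less is known at real places. Radchenko and Wheeler \cite{RW} have recently proved that Stark's numbers are algebraic when $F$ is real quadratic. We know of no construction of Stark units for general abelian extensions of totally real fields of higher degree.

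We do not prove Stark's conjecture, and we prove nothing about the algebraicity of the numbers $\exp\zeta'(\sigma,0)$. Our result is more modest: in every degree, we construct the class that the Stark unit is expected to have modulo squares, and we give formulas for it. The proofs rest on the minus part of the equivariant Tamagawa number conjecture, including the prime $2$. This is established in the preprint \cite{DKS} as a consequence of \cite{DKSW}, and is recalled as Theorem~\ref{t:dks} below. The rest of the introduction gives the precise statements and the idea of the argument.

\subsection*{The class modulo squares and its signs}

Fix a finite set $T$ of primes of $F$ containing an odd prime that is unramified over $\Q$. Let $\Omega$ be the set of finite abelian extensions of $F$ that are unramified at $T$. For $L\in\Omega$, write $G_L=\Gal(L/F)$ and
\[ L_T^\times=\{x\in L^\times : x\equiv 1 \text{ modulo every prime above } T\}. \]
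This group is torsion-free by the hypothesis on $T$. A finite set $S$ of places of $F$ is \emph{admissible} for $L$ if it is disjoint from $T$ and contains the real places and the ramified primes. We let $U_{L,S}$ denote the group of $S$-units in $L_T^\times$. For $\sigma\in G_L$ we let $\zeta_{S,T}(\sigma,s)$ denote the $T$-smoothed partial zeta function. Its value at $s=0$ is an integer.

Let $v$ be a real place of $F$, and fix an extension of $v$ to $\overline F$. Suppose that $v$ splits completely in $K\in\Omega$, and put $G=G_K$. The signs of the conjugates of $x\in K^\times$ at $v$ are recorded by the $G$-equivariant map
\begin{equation}\label{e:sdef}
 s_v(x)=\sum_{\tau\in G,\ \tau(x)<0}\tau^{-1}\in\F_2[G].
\end{equation}

\begin{ithm}\label{t:main}
For each $K\in\Omega$ in which $v$ splits completely and each admissible $S$ with $\#S\ge3$, there is a canonical class
\[ \eps_{K,S}\in U_{K,S}/U_{K,S}^2, \]
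represented by a unit of $\mathcal O_K$, with the following properties.
\begin{enumerate}
\item[(a)] If $(K',S')$ is another such pair with $K\subset K'$ and $S\subset S'$, then
\[ \N_{K'/K}\,\eps_{K',S'}=\eps_{K,S}^{\,\prod_{\fq\in S'-S}(1-\sigma_\fq^{-1})}. \]
\item[(b)] Let $L\in\Omega$ be a quadratic extension of $K$ in which $v$ becomes complex and for which $S$ is admissible. Then for $\tau\in G$ and either lift $\tilde\tau\in G_L$,
\[ \sign_v \tau(\eps_{K,S})=(-1)^{\zeta_{S,T}(\tilde\tau,0)}. \]
\item[(c)] Suppose that the $2$-part of the equivariant Tamagawa number conjecture at $s=0$ holds for some field in $\Omega$ that contains $K$ and a CM extension of $F$. Then $\eps_{K,S}$ is the class of the Stark element.
\end{enumerate}
\end{ithm}

Part (b) has a consequence that can be stated without any mention of the construction: the parities of Shintani's finite sums are always the signs of the conjugates of a unit of $K$.

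\subsection*{A formula in terms of Brumer--Stark units}

Keep the notation of Theorem~\ref{t:main}(b), and define
\[ \theta=\sum_{\sigma\in G_L}\zeta_{S,T}(\sigma,0)\sigma^{-1}\in\Z[G_L],\qquad
\vartheta=\sum_{\tau\in G}\zeta_{S,T}(\tilde\tau,0)\tau^{-1}\in\F_2[G]. \]
For a fractional ideal $\fa$ of $\mathcal O_{L,S}$ prime to $T$, let $u(\fa)\in L_T^\times$ be the Brumer--Stark element. It is the generator of $\fa^\theta$ that has absolute value $1$ at all places above $S$.

\begin{ithm}\label{t:formula}
If $x\in K_T^\times$ generates $\N_{L/K}\fa$, then
\[ u(\fa)\equiv x^{\vartheta}\cdot\eps_{K,S}^{\,s_v(x)}\pmod{(L_T^\times)^2}. \]
If some place of $K$ above $S-\{v\}$ does not split in $L$, then $\fa$ and $x$ can be chosen with $s_v(x)=1$, and the congruence determines $\eps_{K,S}$. For such a choice, and $T$ prime to $2$,
\begin{equation}\label{e:closed}
 \eps_{K,S}\equiv x^{\vartheta}\cdot\frac{2+u(\fa)+u(\fa)^{-1}}{4}\pmod{(K_T^\times)^2}.
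\end{equation}
\end{ithm}

Thus, modulo squares, the unit attached to a real place is determined by the units attached to finite places. Theorem~\ref{t:general} treats any number of split real places, including the case in which $K$ is totally real.

The same formalism gives the following congruence, conjectured by Gross \cite{Gr}. For CM fields $L$ it follows from \cite{DKS} and \cite{BKS}; see also \cite{DK2} and \cite{BBDS}. What is added here is the $2$-part when $L$ is not CM.

\begin{ithm}\label{t:tower}
Let $K\subset L$ be any two fields in $\Omega$, and let $I$ be the kernel of $\Z[G_L]\to\Z[G_K]$. Let $S$ be admissible for $L$ with $\#S\ge3$, and let $\fp\in S$ be a prime that splits completely in $K$. If $u\in U_{K,S}$ is the Brumer--Stark unit attached to a prime $\fP$ of $K$ above $\fp$, then
\[ \sum_{\sigma\in G_L}\zeta_{S,T}(\sigma,0)\sigma^{-1}\equiv\sum_{\tau\in G_K}\bigl(\rec_{\fP}(\tau u)-1\bigr)\tilde\tau^{-1}\pmod{I^2}. \]
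\end{ithm}

\subsection*{The method and earlier work}

The zeta element of an abelian extension of $F$ is conjecturally a basis of a certain line over the group ring. By \cite{DKS}, it does give a basis modulo the ideal $J$ generated by the elements $1+c_w$, where $c_w$ is the complex conjugation at a real place $w$. We lift this to a $2$-adic basis of the whole line. The lift is not unique. However, if $v$ splits in $K$ then $1+c_v=2$ in $\Z[G]$, while the other generators of $J$ annihilate the rank one component. The ambiguity therefore disappears modulo squares.

Congruences of the type proved here were conjectured for the true Stark and Rubin--Stark elements by Gross \cite{Gr}, Mazur--Rubin \cite{MR}, and Sano \cite{Sa}. The prediction for signs was tested numerically by Dummit and Hayes \cite{DH}, and was approached through the Eisenstein cocycle by Dasgupta and Spie\ss\ \cite{DS}. Burns \cite{Bu} and Burns--Kurihara--Sano \cite{BKS} deduced such congruences from the full equivariant Tamagawa number conjecture, and the cofactor computation in Section~\ref{s:compare} is an instance of their method. The idea of producing Euler systems from compatible bases of determinant lines is also not ours; see \cite{Sak} and \cite{BBDS}. Our contributions are the observation that the known minus part fixes these elements modulo squares in every signature, and the resulting unconditional formulas.

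\section{Stickelberger and Rubin--Stark elements}\label{s:elements}

\subsection{Smoothed zeta values}

For $L\in\Omega$ and admissible $S$, define
\begin{align*}
\theta_{L,S}(s)&=\prod_{\ft\in T}(1-\sigma_\ft^{-1}\N\ft^{1-s})\prod_{\fq\notin S}(1-\sigma_\fq^{-1}\N\fq^{-s})^{-1}\\
&=\sum_{\sigma\in G_L}\zeta_{S,T}(\sigma,s)\sigma^{-1},
\end{align*}
and put $\theta_{L,S}=\theta_{L,S}(0)$. This lies in $\Z[G_L]$ by Deligne--Ribet \cite{DR}. When $L$ is a narrow ray class field of modulus $\ff$ and $T=\{\fc\}$ with $\N\fc$ prime, its coefficients are the numbers $\zeta_{\ff,\fc}(\fa,0)$ that are expressed in \cite{CDG} as cap products with the smoothed Shintani cocycle.

For a character $\chi$ of $G_L$ with idempotent $e_\chi$, let $r_S(\chi)$ be the order of vanishing of $\chi(\theta_{L,S}(s))$ at $s=0$. Write $G_w$ for the decomposition group at $w$. By \cite[I.3.4]{Ta},
\begin{equation}\label{e:order}
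 r_S(\chi)=\dim e_\chi(\C\otimes U_{L,S})=
\begin{cases}\#\{w\in S:\chi(G_w)=1\}&\chi\ne1,\\ \#S-1&\chi=1.\end{cases}
\end{equation}
We call $\chi$ \emph{totally odd} if $\chi(c_w)=-1$ for all real places $w$.

\subsection{Rubin--Stark elements}

Label $S=\{v_0,\dots,v_m\}$, and choose a place $w_i$ of $\overline F$ above each $v_i$. Let $X_{L,S}$ be the group of divisors of degree zero supported on the places of $L$ above $S$. The map $x\mapsto-\sum_w\log|x|_w\,w$ induces an isomorphism $\R\otimes U_{L,S}\cong\R\otimes X_{L,S}$. Suppose that the places in $V=\{v_1,\dots,v_r\}$ split completely in $L$. The Rubin--Stark element
\[ \eta^V_{L,S}\in\R\otimes{\textstyle\bigwedge^r_{\Z[G_L]}}U_{L,S} \]
is the preimage of
\[ \Bigl(\lim_{s\to0}s^{-r}\theta_{L,S}(s)\Bigr)(w_1-w_0)\wedge\dots\wedge(w_r-w_0). \]
In particular $\eta^\emptyset_{L,S}=\theta_{L,S}$. For $r=1$ and $\#S\ge3$, Stark's conjecture asserts that $\eta^V_{L,S}\in U_{L,S}$. \emph{We always assume that $\#S\ge r+2$ or that $V$ contains all the real places.}

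\begin{lemma}\label{l:support}
If $w\notin V$ is a real place, then $(1+c_w)\eta^V_{L,S}=0$.
\end{lemma}

\begin{proof}
Here $\#S\ge r+2$. If $\chi(c_w)=1$, then (\ref{e:order}) gives $r_S(\chi)\ge r+1$, so $e_\chi\eta^V_{L,S}=0$.
\end{proof}

We use two standard relations, both immediate from the behavior of Euler factors (see \cite[\S3]{Sa}). For $r=1$, $L\subset L'$, and $S\subset S'$, we have
\begin{equation}\label{e:norm}
 \N_{L'/L}\,\eta^V_{L',S'}=\prod_{\fq\in S'-S}(1-\sigma_\fq^{-1})\cdot\eta^V_{L,S}.
\end{equation}
Next, let $\fq\notin S\cup T$ split completely in $L$, let $\fQ$ be the chosen prime above it, and put $\Ord_\fq(x)=\sum_{\sigma}\ord_\fQ(\sigma x)\sigma^{-1}$. Contraction with this functional gives
\begin{equation}\label{e:ord}
 \Ord_\fq\bigl(\eta^{V\cup\{\fq\}}_{L,S\cup\{\fq\}}\bigr)=\pm\eta^V_{L,S}.
\end{equation}

Suppose that $\#S\ge2$, and let $\fa$ be a fractional ideal of $\mathcal O_{L,S}$ prime to $T$. Choose $h\ge1$ and $\alpha\in L_T^\times$ with $\fa^h=(\alpha)$, and define
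\[ u(\fa)=\alpha^{\theta_{L,S}/h}\in\Q\otimes L_T^\times. \]
By (\ref{e:order}), the element $\theta_{L,S}$ annihilates $U_{L,S}$ and every divisor supported above $S$. Hence $u(\fa)$ is independent of the choices and has absolute value $1$ above $S$. For $\fQ$ as above, comparing regulators shows that
\begin{equation}\label{e:ueta}
 u(\fQ)=\eta^{\{\fq\}}_{L,S\cup\{\fq\}}.
\end{equation}

\section{Normalizing the zeta element}\label{s:zeta}

\subsection{Presentations}\label{s:pres}

We recall from \cite[\S\S2, 3, 5]{BKS} the properties that we need of the complex $R\Gamma_T((\mathcal O_{L,S})_{\mathcal W},\mathbf G_m)$ and of its zeta element. All of them are unconditional. Property (P4) goes back to \cite{Bu}.

\begin{itemize}
\item[(P1)] The complex is represented by a map
\[ \psi=(\psi_1,\dots,\psi_d)\colon P\longrightarrow\Z[G_L]^d \]
with $P$ locally free of rank $d$ and $\ker\psi=U_{L,S}$. The cokernel surjects onto $X_{L,S}$. Under this surjection the $i$th basis vector maps to $w_i-w_0$ for $i\le m$ and to $0$ for $i>m$.

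\item[(P2)] Let $F\subset K\subset L$ and $H=\Gal(L/K)$, and put $N_H=\sum_{h\in H}h$. Taking $H$-coinvariants gives a presentation as in (P1) for $K$. The inclusion $U_{K,S}\to P_H$ sends $x$ to the class of any $\tilde x\in P$ with $N_H\tilde x=x$.

\item[(P3)] The zeta element $z_{L,S}$ is a basis of $\R\otimes\bigwedge^dP$ over $\R[G_L]$. Up to isomorphism, the pair $(\bigwedge^dP,z_{L,S})$ is independent of the presentation and of $S$, and the pair for $K$ is obtained from that for $L$ by base change. If $V=\{v_1,\dots,v_r\}$ splits completely in $L$, then
\[ (\varphi_1\wedge\dots\wedge\varphi_r)(\eta^V_{L,S})=(\varphi_1\wedge\dots\wedge\varphi_r\wedge\psi_{r+1}\wedge\dots\wedge\psi_d)(z_{L,S}) \]
for all $\varphi_i\in\Hom_{G_L}(P,\Z[G_L])$.

\item[(P4)] In the setting of (P2), let $I$ be the kernel of $\Z[G_L]\to\Z[G_K]$. If $1\le i\le m$ and $v_i$ splits completely in $K$, then for $x\in U_{K,S}$,
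\[ \psi_i(\tilde x)\equiv\sum_{\tau\in G_K}\bigl(\rec_{w_i}(\tau x)-1\bigr)\tilde\tau^{-1}\pmod{I^2}, \]
where $\rec_{w_i}$ is the local reciprocity map of $L/K$.
\end{itemize}

The equivariant Tamagawa number conjecture for $L/F$ at $s=0$ states that $z_{L,S}$ is a $\Z[G_L]$-basis of $\bigwedge^dP$.

We note two consequences of (P1). First, $P/U_{L,S}$ is torsion-free, so every $G_L$-homomorphism $U_{L,S}\to\Z[G_L]$ extends to $P$. Second, projecting $X_{L,S}$ onto the divisors above $v_i$ shows that
\begin{equation}\label{e:rows}
 \psi_i(P)\subset\ker\bigl(\Z[G_L]\to\Z[G_L/G_{v_i}]\bigr),\qquad 1\le i\le m.
\end{equation}

\subsection{Lifting the minus part}

\begin{theorem}[Dasgupta--Kakde--Silliman \cite{DKS}]\label{t:dks}
Let $M\in\Omega$ be a CM field with complex conjugation $c$. Then the image of $z_{M,S}$ is a basis of $(\bigwedge^dP)/(1+c)$ over $\Z[G_M]/(1+c)$.
\end{theorem}

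Fix a prime $p$ and an isomorphism $\C\cong\C_p$. For $L\in\Omega$, let $J_L\subset\Z_p[G_L]$ be the ideal generated by the $1+c_w$ with $w$ real, and define
\[ \cB_L=\Bigl\{\beta\in\C_p[G_L]^\times:\beta z_{L,S}\text{ is a basis of }\Z_p\otimes{\textstyle\bigwedge^d}P\Bigr\}. \]
This is a coset of $\Z_p[G_L]^\times$. By (P3), it does not depend on $S$, and it maps to $\cB_K$ for $K\subset L$.

\begin{prop}\label{p:beta}
There is a family $(\beta_L)_{L\in\Omega}$ with $\beta_L\in\cB_L$, compatible with the projections, such that $\chi(\beta_L)=1$ for every totally odd character $\chi$. If $(\beta'_L)$ is another such family, then $\beta_L'\in(1+J_L)\beta_L$ for all $L$.
\end{prop}

\begin{proof}
The fields in $\Omega$ that contain a CM extension of $F$ are cofinal, so it suffices to consider these. For such a field $L$, let $M$ be the subfield fixed by all the products $c_wc_{w'}$. Then $M$ is CM and
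\[ \Z_p[G_L]/J_L=\Z_p[G_M]/(1+c). \]
This ring is $\Z_p$-free, and its homomorphisms to $\C_p$ are the totally odd characters. Hence $J_L$ is exactly the set of elements on which all totally odd characters vanish.

Let $\cB_L^0\subset\cB_L$ be the subset on which all totally odd characters equal $1$. By Theorem~\ref{t:dks}, any $\beta\in\cB_L$ agrees on the totally odd characters with a unit of $\Z_p[G_L]/J_L$. Since $\Z_p[G_L]$ is semilocal, this unit lifts to a unit of $\Z_p[G_L]$. Dividing $\beta$ by the lift shows that $\cB_L^0$ is nonempty. It is compact, and the ratio of any two of its elements lies in $1+J_L$. An inverse limit of nonempty compact sets is nonempty, so the family exists. The last assertion passes to subfields $K\subset L$ because $J_L$ maps onto $J_K$.
\end{proof}

\subsection{The units}

\begin{definition}
Given a family as in Proposition~\ref{p:beta}, put $\eps^V_{L,S}=\beta_L\,\eta^V_{L,S}$.
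\end{definition}

These elements satisfy (\ref{e:norm}) and (\ref{e:ord}), since the $\beta_L$ are compatible and independent of $S$. They also satisfy the formula in (P3), with $z_{L,S}$ replaced by the basis $\beta_Lz_{L,S}$.

\begin{prop}\label{p:units}
Let $V=\{v_1,\dots,v_r\}$ split completely in $L$.
\begin{enumerate}
\item[(i)] If $r\ge1$, the contraction of $\eps^V_{L,S}$ with any $r-1$ elements of $\Hom_{G_L}(U_{L,S},\Z_p[G_L])$ lies in $\Z_p\otimes U_{L,S}$.
\item[(ii)] If $V$ contains no real place, then $\eps^V_{L,S}=\eta^V_{L,S}$.
\item[(iii)] If $p=2$, then $\eps^V_{L,S}$ is independent of the family $(\beta_L)$ and of the isomorphism $\C\cong\C_2$, up to multiplication by $1+2\Z_2[G_L]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Extend the functionals $\varphi_2,\dots,\varphi_r$ to $P$, and choose a basis of $\Z_p\otimes P$ whose exterior product is $\beta_Lz_{L,S}$. By (P3), the contraction is up to sign the vector of maximal minors of the $(d-1)\times d$ matrix with rows $\varphi_2,\dots,\varphi_r,\psi_{r+1},\dots,\psi_d$. It therefore lies in
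\[ (\Z_p\otimes P)\cap(\C_p\otimes U_{L,S})=\Z_p\otimes U_{L,S}. \]

(ii) By Lemma~\ref{l:support}, $\eta^V_{L,S}$ is supported on the totally odd characters, on which $\beta_L$ equals $1$.

(iii) If $w\in V$ is real, then $1+c_w=2$. If $w\notin V$ is real, then $1+c_w$ annihilates $\eps^V_{L,S}$ by Lemma~\ref{l:support}. Hence $J_L\,\eps^V_{L,S}\subset2\Z_2[G_L]\,\eps^V_{L,S}$, and Proposition~\ref{p:beta} gives independence of the family.

By (P3), $\eps^V_{L,S}$ depends only on the $2$-adic basis $\beta_Lz_{L,S}$. The bases that occur are the compatible lifts of the integral bases in Theorem~\ref{t:dks}, and this description does not involve the isomorphism $\C\cong\C_2$.
\end{proof}

\begin{remark}\label{r:bs}
By (\ref{e:ueta}) and parts (i) and (ii) for all $p$, we have $u(\fQ)\in L_T^\times$ for every prime $\fQ$ that is split completely over $F$. By Chebotarev's theorem, every ideal $\fa$ has the form $\alpha\fQ$ for such a prime and some $\alpha\in L_T^\times$. Therefore $u(\fa)=\alpha^{\theta_{L,S}}u(\fQ)$ lies in $L_T^\times$. This recovers the Brumer--Stark theorem for $L$ in the form used in the introduction.
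\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:tower}]
Label $\fp=v_1$, so that $u=\eta^{\{\fp\}}_{K,S}$. Both sides of the congruence lie in $I$, and $I/I^2$ is finite, so we may work over $\Z_p$ for each $p$ in turn. Define $e\in\Z_p\otimes P$ by
\[ \varphi(e)=(\varphi\wedge\psi_2\wedge\dots\wedge\psi_d)(\beta_Lz_{L,S})\quad\text{for all functionals }\varphi. \]
By (P3) and Proposition~\ref{p:units}(ii), we have $\psi_1(e)=\theta_{L,S}$. The same two facts for $K$, together with (P2), give $N_He=u$. The result is now (P4) with $\tilde u=e$.
\end{proof}

\section{Comparison with Brumer--Stark units}\label{s:compare}

From now on $p=2$.

\subsection{The general formula}

Let $V=\{v_1,\dots,v_r\}$, with $r\ge1$, be a set of real places that split completely in $K\in\Omega$. Write $G=G_K$, $c_i=c_{v_i}$, and $s_i=s_{v_i}$ as in (\ref{e:sdef}). Let $L\in\Omega$ be an extension of $K$ such that
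\[ H=\Gal(L/K)=\langle c_1,\dots,c_r\rangle\cong(\Z/2\Z)^r, \]
and let $S\supsetneq V$ be admissible for $L$. Put
\[ N=\prod_{i=1}^r(1+c_i)=N_H,\qquad D=\prod_{i=1}^r(1-c_i), \]
so that $N\equiv D\pmod2$.

By Lemma~\ref{l:support}, $\zeta_{S,T}(c_i\sigma,0)=-\zeta_{S,T}(\sigma,0)$. Hence for any choice of lifts $\tilde\tau$,
\[ \theta_{L,S}=D\tilde\vartheta,\qquad\tilde\vartheta=\sum_{\tau\in G}\zeta_{S,T}(\tilde\tau,0)\tilde\tau^{-1}. \]
Let $\vartheta$ be the image of $\tilde\vartheta$ in $\F_2[G]$. The annihilator of $D$ in $\Z_2[G_L]$ is generated by the elements $1+c_i$, and these vanish in $\F_2[G]$. Consequently
\begin{equation}\label{e:vartheta}
 \text{if }\Delta\in\Z_2[G_L]\text{ and }D\Delta=\pm\theta_{L,S},\text{ then }\Delta\text{ maps to }\vartheta.
\end{equation}

Since $U_{K,S}$ is a free abelian group, each $s_i$ lifts to a $G$-homomorphism $\tilde s_i\colon U_{K,S}\to\Z_2[G]$. Let
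\[ \eps_i\in U_{K,S}/U_{K,S}^2 \]
be the class of the contraction of $\eps^V_{K,S}$ with the $\tilde s_j$ for $j\ne i$. By Proposition~\ref{p:units}(i) and (iii), this class depends neither on the lifts nor on the family $(\beta_L)$. When $r=1$, it is simply the class of $\eps^V_{K,S}$.

\begin{theorem}\label{t:general}
We have
\begin{equation}\label{e:signs}
 (\tilde s_1\wedge\dots\wedge\tilde s_r)(\eps^V_{K,S})\equiv\vartheta\pmod 2.
\end{equation}
Furthermore, let $\fa$ be a fractional ideal of $\mathcal O_{L,S}$ prime to $T$, and suppose that $x\in K_T^\times$ generates $\N_{L/K}\fa$. Then
\begin{equation}\label{e:general}
 u(\fa)\equiv x^\vartheta\prod_{i=1}^r\eps_i^{\,s_i(x)}\pmod{(L_T^\times)^2}.
\end{equation}
\end{theorem}

The proof has three parts. We reduce to the case of a split prime, then divide the rows of $\psi$ indexed by $V$ by the elements $1-c_i$, and finally read off both formulas from the adjugate of the resulting matrix.

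\subsection{Proof of the formula}

\begin{lemma}\label{l:reduce}
It suffices to prove (\ref{e:general}) when $\fa$ is a prime $\fQ$ lying above a prime $\fq$ of $F$ that splits completely in $L$.
\end{lemma}

\begin{proof}
Write $\fa=\alpha\fQ$ as in Remark~\ref{r:bs}. Both sides of (\ref{e:general}) are multiplicative in the pair $(\fa,x)$, so it is enough to check the formula for the pair $((\alpha),\alpha^N)$. A norm from $L$ is positive at every place of $K$ above $V$, so $s_i(\alpha^N)=0$ for all $i$. On the other hand,
\[ u((\alpha))=\alpha^{D\tilde\vartheta}\equiv(\alpha^N)^{\tilde\vartheta}\pmod{(L_T^\times)^2}.\qedhere \]
\end{proof}

Fix such a prime $\fQ$, put $S'=S\cup\{\fq\}$, and label $\fq=v_{r+1}$. Let $R=\Z_2[G_L]$, and let $\psi\colon P\to R^d$ now denote the presentation (P1) for $(L,S')$ tensored with $\Z_2$. Choose a basis of $P$ with exterior product $\beta_Lz_{L,S'}$. We write unit groups additively as submodules of $P$, and use a bar for passage to $H$-coinvariants.

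By (\ref{e:rows}) and the freeness of $P$, we have $\psi_{r+1}=0$, and there are functionals $a_i\colon P\to R$ with
\[ \psi_i=(1-c_i)a_i,\qquad1\le i\le r. \]
Extend $\Ord_\fq$ to a functional $o\colon P\to R$. Consider the square matrix $A$ with rows
\[ a_1,\dots,a_r,\ o,\ \psi_{r+2},\dots,\psi_d. \]
Let $\Delta=\det A$, and let $e_1,\dots,e_d\in P$ be the columns of the adjugate of $A$. If $A_j$ denotes the $j$th row, then
\begin{equation}\label{e:cramer}
 A_j(e_i)=\delta_{ij}\Delta,\qquad\Delta y=\sum_{j=1}^dA_j(y)e_j\quad\text{for }y\in P.
\end{equation}

\begin{lemma}\label{l:rows}
On $\Z_2\otimes U_{K,S'}\subset\overline P$, the functional $\bar o$ is the functional $\Ord_\fq$ for the field $K$, and $\bar a_i$ is a lift of $s_i$.
\end{lemma}

\begin{proof}
Let $y\in U_{K,S'}$ and write $y=N\tilde y$, so that $o(y)=N\,o(\tilde y)$. Since $\fQ$ is unramified over $K$, we also have $o(y)=N\sum_{\tau\in G}\ord_{\fQ\cap K}(\tau y)\tilde\tau^{-1}$. Multiplication by $N$ is injective on $\overline R$, which proves the first assertion.

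The element $\rec_{w_i}(\tau y)$ equals $c_i$ if $\tau y$ is negative at $w_i$, and is trivial otherwise. Under the isomorphism $I/I^2\cong H\otimes\F_2[G]$, property (P4) therefore reads
\[ c_i\otimes\bar a_i(y)=c_i\otimes s_i(y). \]
Since $c_i$ is a nonzero element of the $\F_2$-vector space $H$, the second assertion follows.
\end{proof}

\begin{lemma}\label{l:columns}
The determinant and the adjugate of $A$ have the following properties.
\begin{enumerate}
\item[(i)] We have $De_{r+1}=\pm u(\fQ)$ and $e_{r+1}\in\Z_2\otimes U_{L,S'}$.
\item[(ii)] The image of $\Delta$ in $\F_2[G]$ is $\vartheta$.
\item[(iii)] For $i\le r$, the element $Ne_i$ lies in $\Z_2\otimes U_{K,S}$ and represents $\eps_i$.
\item[(iv)] We have $\overline\Delta=\pm(\bar a_1\wedge\dots\wedge\bar a_r)(\eps^V_{K,S})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any functional $\varphi$, the value $\varphi(e_j)$ is the determinant of the matrix obtained from $A$ by replacing its $j$th row with $\varphi$. Taking $j=r+1$ and multiplying the first $r$ rows by the elements $1-c_i$, we find
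\begin{align*}
\varphi(De_{r+1})&=(\psi_1\wedge\dots\wedge\psi_r\wedge\varphi\wedge\psi_{r+2}\wedge\dots\wedge\psi_d)(\beta_Lz_{L,S'})\\
&=\pm\varphi\bigl(\eps^{\{\fq\}}_{L,S'}\bigr),
\end{align*}
by (P3) with the places relabeled. The first claim in (i) now follows from Proposition~\ref{p:units}(ii) and (\ref{e:ueta}). By (\ref{e:cramer}), the vector $e_{r+1}$ is annihilated by $a_1,\dots,a_r$ and by $\psi_{r+2},\dots,\psi_d$. It therefore lies in $\ker\psi$, which is the second claim.

Applying $o$ to (i) gives $D\Delta=\pm\Ord_\fq(u(\fQ))=\pm\theta_{L,S}$. Thus (ii) follows from (\ref{e:vartheta}).

For arbitrary functionals $\varphi_1,\dots,\varphi_r$ on $\overline P$, property (P3) for $K$ and (\ref{e:ord}) give
\begin{align*}
\det(\varphi_1,\dots,\varphi_r,\bar o,\bar\psi_{r+2},\dots,\bar\psi_d)
&=(\varphi_1\wedge\dots\wedge\varphi_r\wedge\bar o)\bigl(\eps^{V\cup\{\fq\}}_{K,S'}\bigr)\\
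&=\pm(\varphi_1\wedge\dots\wedge\varphi_r)(\eps^V_{K,S}).
\end{align*}
Taking $\varphi_j=\bar a_j$ for all $j$ proves (iv). Taking $\varphi_j=\bar a_j$ for $j\ne i$ and letting $\varphi_i$ vary shows that $\bar e_i$ is, up to sign, the contraction of $\eps^V_{K,S}$ with the $\bar a_j$ for $j\ne i$. By (P2), the unit with image $\bar e_i$ is $Ne_i$. Hence (iii) follows from Lemma~\ref{l:rows}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Formula (\ref{e:signs}) follows from Lemma~\ref{l:rows} and parts (ii) and (iv) of Lemma~\ref{l:columns}.

For (\ref{e:general}), we may assume by Lemma~\ref{l:reduce} that $\fa=\fQ$. Then $x\in U_{K,S'}$, so $\psi(x)=0$ and $x=N\tilde x$ for some $\tilde x\in P$. The divisor of $x$ away from $S$ is $\sum_{h\in H}h\fQ$, so $o(x)=N$. The second identity in (\ref{e:cramer}) becomes
\begin{equation}\label{e:exact}
 \Delta x=\sum_{i=1}^ra_i(\tilde x)\,Ne_i+Ne_{r+1}.
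\end{equation}
By Lemma~\ref{l:columns}, each term lies in $\Z_2\otimes U_{L,S'}$. We reduce the terms modulo $2$ in this module. Since $x$ is fixed by $H$, the left side reduces to $\vartheta x$. By Lemmas~\ref{l:rows} and~\ref{l:columns}(iii), the $i$th summand reduces to $s_i(x)\eps_i$. Finally, $e_{r+1}$ itself lies in $\Z_2\otimes U_{L,S'}$, so
\[ Ne_{r+1}\equiv De_{r+1}\equiv u(\fQ)\pmod2. \]
Thus (\ref{e:exact}) reduces to (\ref{e:general}).
\end{proof}

\section{The case of rank one}\label{s:rankone}

Let $V=\{v\}$ and $\#S\ge3$. We define $\eps_{K,S}\in U_{K,S}/U_{K,S}^2$ to be the class of $\eps^V_{K,S}$. It is well defined and canonical by Proposition~\ref{p:units}.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $e_\chi\eps^V_{K,S}\ne0$, then $r_S(\chi)=1$. By (\ref{e:order}), $\chi$ is then nontrivial on the decomposition group of every finite place in $S$. Hence all valuations of $\eps^V_{K,S}$ vanish, and its class is represented by a unit of $\mathcal O_K$.

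Part (a) is (\ref{e:norm}) multiplied by $\beta_K$. Part (b) is (\ref{e:signs}) for $r=1$, read one coefficient at a time.

For (c), let $L'$ be the field in question. The hypothesis says that $1\in\cB^0_{L'}$. Hence $\beta_{L'}\in1+J_{L'}$, and so $\beta_K\in1+J_K$. As in the proof of Proposition~\ref{p:units}(iii), the elements $\eps^V_{K,S}$ and $\eta^V_{K,S}$ then differ by a factor in $1+2\Z_2[G]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:formula}]
The first congruence is (\ref{e:general}) for $r=1$.

Suppose that some place of $K$ above $S-\{v\}$ does not split in $L$. Let $C$ be the group of fractional ideals of $\mathcal O_{K,S}$ prime to $T$, modulo the principal ideals $(y)$ with $y\in K_T^\times$ and $s_v(y)=0$. Every place above $S-\{v\}$ splits completely in the corresponding class field $K_C$, so $L\cap K_C=K$. By class field theory, every class in $C$ therefore contains the norm of an ideal of $\mathcal O_{L,S}$.

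By weak approximation, choose $x_0\in K_T^\times$ with $s_v(x_0)=1$. Then $(x_0y)=\N_{L/K}\fa$ for some $\fa$ and some $y$ as above, and $x=x_0y$ satisfies $s_v(x)=1$.

The map $K_T^\times/(K_T^\times)^2\to L_T^\times/(L_T^\times)^2$ is injective. Indeed, if $y\in L_T^\times$ and $y^2\in K$, then $y^{c_v-1}$ is a torsion element of $L_T^\times$, so $y\in K$. Moreover, a square root of an $S$-unit is an $S$-unit. Hence the congruence $\eps_{K,S}\equiv x^\vartheta u(\fa)$ determines $\eps_{K,S}$.

Finally, suppose that $T$ is prime to $2$, and write $u=u(\fa)$ and $y=(1+u)/2\in L_T^\times$. Since $u^{c_v}=u^{-1}$, we have
\[ u=y^{1-c_v}\equiv y^{1+c_v}=\frac{2+u+u^{-1}}4\pmod{(L_T^\times)^2}. \]
Together with the injectivity just proved, this gives (\ref{e:closed}).
\end{proof}

\subsection{An example}

We close by checking the sign formula in a case where the Stark unit is known. Let $F=\Q(\sqrt5)$ and $\phi=(1+\sqrt5)/2$. Let $v$ be the real place at which $\phi>0$, and let $v'$ be the other real place. Take
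\[ K=F(\sqrt\phi),\qquad L=K(\sqrt{-1}),\qquad S=\{v,v',2\},\qquad T=\{\ft\}, \]
where $\ft$ is the prime above $11$ at which $\phi\equiv4$.

The only totally odd character of $G_L$ is that of $F(\sqrt{-1})/F$. Its $L$-value at $s=0$ is $L(\chi_{-4},0)L(\chi_{-20},0)=1$, and its smoothing factor is $1+11$. Hence
\[ \theta_{L,S}=3(1-c_v)(1-c_{v'}). \]
All four coefficients are odd. By Theorem~\ref{t:main}(b), the class $\eps_{K,S}$ is negative at both real places of $K$.

On the other hand, put $\rho=\phi+\sqrt\phi$. This unit has relative norm $1$ and is positive at both real places. The field $K$ has class number $1$ and regulator $\log\phi\cdot\log\rho$, so the character $\chi$ of $K/F$ satisfies $L'(\chi,0)=\log\rho$. The prime $\ft$ splits in $K$, so the smoothing factor is $1-11$, and the Stark unit is $\pm\rho^5$. Modulo the two primes above $\ft$ we have $\rho\equiv6$ and $\rho\equiv2$, and $6^5\equiv2^5\equiv-1\pmod{11}$. The Stark unit is therefore $-\rho^5$, which has the predicted signs.

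\begin{thebibliography}{DKSW}

\bibitem[BBDS]{BBDS} D.~Bullach, D.~Burns, A.~Daoud, S.~Seo, Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems, arXiv:2111.14689.

\bibitem[Bu]{Bu} D.~Burns, Congruences between derivatives of abelian $L$-functions at $s=0$, \emph{Invent. Math.} 169 (2007).

\bibitem[BKS]{BKS} D.~Burns, M.~Kurihara, T.~Sano, On zeta elements for $\mathbf G_m$, \emph{Doc. Math.} 21 (2016).

\bibitem[CDG]{CDG} P.~Charollois, S.~Dasgupta, M.~Greenberg, Integral Eisenstein cocycles on $\mathbf{GL}_n$, II: Shintani's method, \emph{Comment. Math. Helv.} 90 (2015).

\bibitem[DK1]{DK1} S.~Dasgupta, M.~Kakde, On the Brumer--Stark conjecture, \emph{Ann. of Math.} 197 (2023).

\bibitem[DK2]{DK2} S.~Dasgupta, M.~Kakde, Brumer--Stark units and explicit class field theory, \emph{Duke Math. J.} 173 (2024).

\bibitem[DKS]{DKS} S.~Dasgupta, M.~Kakde, J.~Silliman, preprint on the minus part of the equivariant Tamagawa number conjecture (2023), arXiv:2312.09849.

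\bibitem[DKSW]{DKSW} S.~Dasgupta, M.~Kakde, J.~Silliman, J.~Wang, The Brumer--Stark conjecture over $\Z$, arXiv:2310.16399.

\bibitem[DKV]{DKV} S.~Dasgupta, M.~Kakde, K.~Ventullo, On the Gross--Stark conjecture, \emph{Ann. of Math.} 188 (2018).

\bibitem[DS]{DS} S.~Dasgupta, M.~Spie\ss, Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem[DR]{DR} P.~Deligne, K.~Ribet, Values of abelian $L$-functions at negative integers over totally real fields, \emph{Invent. Math.} 59 (1980).

\bibitem[DH]{DH} D.~Dummit, D.~Hayes, Checking the $\fp$-adic Stark conjecture when $\fp$ is archimedean, in \emph{Algorithmic Number Theory (ANTS-II)}, Springer, 1996.

\bibitem[Gr]{Gr} B.~Gross, On the values of abelian $L$-functions at $s=0$, \emph{J. Fac. Sci. Univ. Tokyo} 35 (1988).

\bibitem[MR]{MR} B.~Mazur, K.~Rubin, Refined class number formulas for $\mathbf G_m$, \emph{J. Th\'eor. Nombres Bordeaux} 28 (2016).

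\bibitem[RW]{RW} D.~Radchenko, C.~Wheeler, Real quadratic fields and finite quantum dilogarithms I, arXiv:2609.21892.

\bibitem[Sak]{Sak} R.~Sakamoto, A higher rank Euler system for $\mathbf G_m$ over a totally real field, \emph{Amer. J. Math.} 145 (2023).

\bibitem[Sa]{Sa} T.~Sano, Refined abelian Stark conjectures and the equivariant leading term conjecture of Burns, \emph{Compos. Math.} 150 (2014).

\bibitem[Ta]{Ta} J.~Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
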